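\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{framed}
\usepackage[a4paper, left=2.5cm, right=2cm, top=2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\sess}{\sigma_{\mathrm{ess}}}
\newcommand{\wt}{\widetilde}

\begin{document}
\begin{abstract}
We study the local long-time limits of the doubly infinite Toda lattice with arbitrary bounded initial data. For each limit the spectrum splits at a single point. On one side the limit is reflectionless on the absolutely continuous spectrum of the right half of the initial datum, and on the other side on that of the left half. This extends Remling's theorem from the shift to the Toda flow. It gives soliton resolution in $\ell^\infty$ for all data of finite energy, and an analogous result on every finite-gap background.
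\end{abstract}
\title{Reflectionless limits and soliton resolution in the Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec: intro}
In Flaschka's variables the Toda lattice reads
\begin{equation}\label{equ: toda}
 \dot a_n=a_n(b_{n+1}-b_n),\qquad \dot b_n=2(a_n^2-a_{n-1}^2),\qquad n\in\Z.
\end{equation}
Throughout, the initial data are real and satisfy
\begin{equation}\label{equ: data}
 a_n>0,\qquad \sup_n\,(a_n+a_n^{-1}+|b_n|)<\infty .
\end{equation}
There is a unique global bounded solution, and the Jacobi matrices
\[
 (J(t)\psi)(n)=a_n(t)\psi(n+1)+b_n(t)\psi(n)+a_{n-1}(t)\psi(n-1)
\]
on $\ell^2(\Z)$ are unitarily equivalent to $J:=J(0)$, see \cite[Chapter 12]{Teschl}. If $a_n-1$ and $b_n$ decay fast enough, inverse scattering shows that the solution breaks up into finitely many solitons and a uniformly decaying part. That theory does not cover data which merely have finite energy. Such data can have infinitely many eigenvalues and embedded singular spectrum. Our aim is a description of the long-time behaviour which assumes nothing but (\ref{equ: data}).

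Let $J_\pm$ be the restriction of $J$ to $\{\pm n\geq1\}$, and set
\[
 m_\pm(z):=\langle\delta_{\pm1},(J_\pm-z)^{-1}\delta_{\pm1}\rangle,\qquad
 \Sigma_\pm:=\{\lambda\in\R : 0<\im m_\pm(\lambda+\ii0)<\infty\}.
\]
The sets $\Sigma_\pm$ are the essential supports of the absolutely continuous spectra of $J_\pm$. We write $\tau^nJ$ for the matrix with entries $(a_{n+m},b_{n+m})_{m\in\Z}$. Since $\|J(t)\|$ is constant, every sequence $\tau^{n_k}J(t_k)$ has a subsequence which converges entrywise to some $\wt J$. If some $\wt a_m$ vanish, then $\wt J$ is a direct sum of Jacobi matrices with positive off-diagonal entries, which we call its \emph{blocks}. Otherwise $\wt J$ is its own only block. A Jacobi matrix $B$ is \emph{reflectionless} on a set $A\subset\R$ if, for every site $m$,
\[
 \re\,\langle\delta_m,(B-\lambda-\ii0)^{-1}\delta_m\rangle=0\qquad\text{for almost every }\lambda\in A.
\]

\begin{thm}\label{thm: main}
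Assume (\ref{equ: data}). Let $t_k\geq0$ and $n_k\in\Z$ satisfy $|n_k|+t_k\to\infty$, and suppose that $\tau^{n_k}J(t_k)\to\wt J$ entrywise. Then for every block $B$ of $\wt J$ there is $\xi\in[-\infty,\infty]$ such that
\begin{enumerate}[(i)]
 \item $B$ is reflectionless on $\big(\Sigma_-\cap(-\infty,\xi)\big)\cup\big(\Sigma_+\cap(\xi,\infty)\big)$;
 \item $\sigma(B)\subset\big(\sess(J_-)\cap(-\infty,\xi)\big)\cup\{\xi\}\cup\big(\sess(J_+)\cap(\xi,\infty)\big)$.
\end{enumerate}
If $\Sigma_+\cap\Sigma_-$ has positive measure, then all $\wt a_m$ are positive, so $B=\wt J$.
\end{thm}

The same holds for every flow of the Toda hierarchy, with at most $d$ dividing points for a flow of degree $d$ (Theorem \ref{thm: hierarchy}).

To state the first consequence, let $J^0$ be the free matrix, $a_n\equiv1$, $b_n\equiv0$. For $\lambda=\pm2\cosh\kappa$ with $\kappa>0$, and $x\in\R$, the \emph{soliton} $\sol_{\lambda,x}$ is the matrix with
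\begin{equation}\label{equ: soliton}
\begin{aligned}
 a_n^2&=1+\sinh^2\kappa\,\sech^2\big(\kappa(n-x)\big),\\
 b_n&=\pm\sinh\kappa\,\big[\tanh\big(\kappa(n-x)\big)-\tanh\big(\kappa(n-1-x)\big)\big].
\end{aligned}
\end{equation}
Its only eigenvalue is $\lambda$. Under (\ref{equ: toda}) its center $x$ moves with velocity $v_\lambda:=\mp2\kappa^{-1}\sinh\kappa$. We write $\|\cdot\|_\infty$ for the supremum of the moduli of the entries of a matrix.

\begin{th m}\end{th m}
\end{document}
```The block above was cut off. The complete paper follows and replaces it.

```latex
\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{framed}
\usepackage[a4paper, left=2.5cm, right=2cm, top=2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

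\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\sess}{\sigma_{\mathrm{ess}}}
\newcommand{\wt}{\widetilde}

\begin{document}
\begin{abstract}
We study the local long-time limits of the doubly infinite Toda lattice with arbitrary bounded initial data. For each limit the spectrum splits at a single point. On one side the limit is reflectionless on the absolutely continuous spectrum of the right half of the initial datum, and on the other side on that of the left half. This extends Remling's theorem from the shift to the Toda flow. It gives soliton resolution in $\ell^\infty$ for all data of finite energy, and an analogous result on every finite-gap background.
\end{abstract}
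\title{Reflectionless limits and soliton resolution in the Toda lattice}
\maketitle

\section{Introduction}\label{sec: intro}
In Flaschka's variables the Toda lattice reads
\begin{equation}\label{equ: toda}
 \dot a_n=a_n(b_{n+1}-b_n),\qquad \dot b_n=2(a_n^2-a_{n-1}^2),\qquad n\in\Z.
\end{equation}
Throughout, the initial data are real and satisfy
\begin{equation}\label{equ: data}
 a_n>0,\qquad \sup_n\,(a_n+a_n^{-1}+|b_n|)<\infty .
\end{equation}
There is a unique global bounded solution, and the Jacobi matrices
\[
 (J(t)\psi)(n)=a_n(t)\psi(n+1)+b_n(t)\psi(n)+a_{n-1}(t)\psi(n-1)
\]
on $\ell^2(\Z)$ are unitarily equivalent to $J:=J(0)$, see \cite[Chapter 12]{Teschl}. If $a_n-1$ and $b_n$ decay fast enough, inverse scattering shows that the solution breaks up into finitely many solitons and a uniformly decaying part. That theory does not cover data which merely have finite energy. Such data can have infinitely many eigenvalues and embedded singular spectrum. Our aim is a description of the long-time behaviour which assumes nothing but (\ref{equ: data}).

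Let $J_\pm$ be the restriction of $J$ to $\{\pm n\geq1\}$, and set
\[
 m_\pm(z):=\langle\delta_{\pm1},(J_\pm-z)^{-1}\delta_{\pm1}\rangle,\qquad
 \Sigma_\pm:=\{\lambda\in\R : 0<\im m_\pm(\lambda+\ii0)<\infty\}.
\]
The sets $\Sigma_\pm$ are the essential supports of the absolutely continuous spectra of $J_\pm$. We write $\tau^nJ$ for the matrix with entries $(a_{n+m},b_{n+m})_{m\in\Z}$. Since $\|J(t)\|$ is constant, every sequence $\tau^{n_k}J(t_k)$ has a subsequence which converges entrywise to some $\wt J$. If some $\wt a_m$ vanish, then $\wt J$ is a direct sum of Jacobi matrices with positive off-diagonal entries, which we call its \emph{blocks}. Otherwise $\wt J$ is its own only block. A Jacobi matrix $B$ is \emph{reflectionless} on a set $A\subset\R$ if, for every site $m$,
\[
 \re\,\langle\delta_m,(B-\lambda-\ii0)^{-1}\delta_m\rangle=0\qquad\text{for almost every }\lambda\in A.
\]

\begin{thm}\label{thm: main}
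Assume (\ref{equ: data}). Let $t_k\geq0$ and $n_k\in\Z$ satisfy $|n_k|+t_k\to\infty$, and suppose that $\tau^{n_k}J(t_k)\to\wt J$ entrywise. Then for every block $B$ of $\wt J$ there is $\xi\in[-\infty,\infty]$ such that
\begin{enumerate}[(i)]
 \item $B$ is reflectionless on $\big(\Sigma_-\cap(-\infty,\xi)\big)\cup\big(\Sigma_+\cap(\xi,\infty)\big)$;
 \item $\sigma(B)\subset\big(\sess(J_-)\cap(-\infty,\xi)\big)\cup\{\xi\}\cup\big(\sess(J_+)\cap(\xi,\infty)\big)$.
\end{enumerate}
If $\Sigma_+\cap\Sigma_-$ has positive measure, then all $\wt a_m$ are positive, so $B=\wt J$.
\end{thm}

The same holds for every flow of the Toda hierarchy, with at most $d$ dividing points for a flow of degree $d$ (Theorem \ref{thm: hierarchy}).

To state the first consequence, let $J^0$ be the free matrix, $a_n\equiv1$, $b_n\equiv0$. For $\lambda=\pm2\cosh\kappa$ with $\kappa>0$, and $x\in\R$, the \emph{soliton} $\sol_{\lambda,x}$ is the matrix with
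\begin{equation}\label{equ: soliton}
\begin{aligned}
 a_n^2&=1+\sinh^2\kappa\,\sech^2\big(\kappa(n-x)\big),\\
 b_n&=\pm\sinh\kappa\,\big[\tanh\big(\kappa(n-x)\big)-\tanh\big(\kappa(n-1-x)\big)\big].
\end{aligned}
\end{equation}
Its only eigenvalue is $\lambda$. Under (\ref{equ: toda}) its center $x$ moves with velocity $v_\lambda:=\mp2\kappa^{-1}\sinh\kappa$. We write $\|\cdot\|_\infty$ for the supremum of the moduli of the entries of a matrix.

\begin{thm}\label{thm: resolution}
Suppose that $\sess(J)=[-2,2]$ and that $[-2,2]\setminus\Sigma_\pm$ are null sets. This holds for all data of finite energy, that is, whenever $\sum_n\big((a_n-1)^2+b_n^2\big)<\infty$. Let $\mathcal Z:=\sigma(J)\setminus[-2,2]$. Then there are functions $x_\lambda(t)$, $\lambda\in\mathcal Z$, with $x_\lambda(t)/t\to v_\lambda$, such that for every finite set $\Lambda\subset\mathcal Z$
\begin{equation}\label{equ: resolution}
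 \limsup_{t\to\infty}\Big\|J(t)-J^0-\sum_{\lambda\in\Lambda}\big(\sol_{\lambda,x_\lambda(t)}-J^0\big)\Big\|_\infty
 \leq\sup_{\lambda\in\mathcal Z\setminus\Lambda}\big(|\lambda|-2\big).
\end{equation}
The right side is read as $0$ if $\Lambda=\mathcal Z$.
\end{thm}

The set $\mathcal Z$ can accumulate only at $\pm2$. Hence the remainder in (\ref{equ: resolution}) tends to zero if $\Lambda$ grows slowly enough with $t$. The second consequence concerns periodic and quasi-periodic backgrounds.

\begin{thm}\label{thm: finite gap}
Let $E$ be a finite union of non-degenerate compact intervals. Suppose that $\sess(J)=E$ and that $E\setminus\Sigma_\pm$ are null sets. Let $\mathcal T$ be the set of Jacobi matrices on $\Z$ with positive off-diagonal entries which are reflectionless on $E$, and whose spectrum consists of $E$ and at most one eigenvalue of $J$. Then for every $L$
\[
 \lim_{t\to\infty}\ \sup_{n\in\Z}\ \inf_{\wt J\in\mathcal T}\ \max_{|m|\leq L}\big(|a_{n+m}(t)-\wt a_m|+|b_{n+m}(t)-\wt b_m|\big)=0 .
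\]
\end{thm}

The elements of $\mathcal T$ with spectrum $E$ form the isospectral torus of finite-gap solutions \cite[Chapters 8, 9]{Teschl}. The hypotheses hold for every $\ell^2$ perturbation, of any size, of an element of this torus. Indeed, for such a perturbation $\log\im m_\pm(\lambda+\ii0)$ is locally integrable in the interior of $E$. This is due to Killip and Simon \cite{KS} for $E=[-2,2]$, to Damanik, Killip and Simon \cite{DKS} for periodic backgrounds with all gaps open, and to Yuditskii \cite{Yuditskii} in general.

The long-time behaviour of decaying solutions was found by Kamvissis \cite{Kamvissis} and by Kr\"uger and Teschl \cite{KT1}. Finite-gap backgrounds are treated in \cite{KaT,KT2}, and step-like data in \cite{VDO,DKKZ,EMT}. All these works require at least a finite first moment of the perturbation. In return they give rates and phases, which we do not obtain. In the energy space, Mizumachi \cite{Mizumachi} proved the asymptotic stability of one soliton under small perturbations. Recent work of Aggarwal and Nicoletti \cite{AN} concerns the hydrodynamic limit for random data, which is a different question.

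The closest result on general data is Remling's theorem \cite{Remling1}, which builds on work of Breimesser and Pearson \cite{BP}. It states that every limit of $\tau^nJ$ as $n\to+\infty$ is reflectionless on $\Sigma_+$. For data (\ref{equ: data}) this is the case $t_k=0$, $\xi=-\infty$ of Theorem \ref{thm: main}. In \cite{Remling2} Remling showed that the Toda flows preserve the modulus of a generalized reflection coefficient and that this modulus cannot increase in a limit. He also discussed the problem of obtaining the stronger conclusion that limits are reflectionless. The proof in \cite{Remling1} uses that spatial transfer matrices map the upper half plane into itself, and transfer matrices in time do not have this property. To our knowledge Theorems \ref{thm: main}--\ref{thm: finite gap} are new, and Theorem \ref{thm: resolution} is new even for $\ell^2$ data.

We take the idea of dividing the spectrum from the scheme which Saalmann \cite{Saalmann} used for $N$-solitons of the cubic NLS equation, and which comes from \cite{DZ,DM,CJ}. There one divides the spectrum at the point $\xi$ where the real part of the phase changes sign, and uses opposite normalizations on the two sides. The remaining failure of analyticity is treated as a $\overline\partial$-problem, and only the poles at $\xi$ survive. In our setting there are no scattering data and no explicit phase. We construct the phase as a limit and prove that it changes sign only once. The two normalizations have an analogue in two functions $X_\pm$ which solve the same $\overline\partial$-problem. Each differs from the decaying solution by an entire function. The main estimate says that on the correct side of $\xi$ this entire function stays bounded, also on the real axis.

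Section \ref{sec: weyl} introduces $X_\pm$ and identifies the solitons. The phase is studied in Section \ref{sec: separating}, the main estimate is proved in Section \ref{sec: dbar}, and Section \ref{sec: last} draws the local conclusions. The theorems are deduced in Sections \ref{sec: proof1} and \ref{sec: proof2}.

\section{Weyl Solutions and Soliton Solutions}\label{sec: weyl}
For a matrix $A$ let $A^>$, $A^=$, $A^<$ be its parts above, on and below the diagonal. Fix $d\geq1$. Let $p$ be a real polynomial of degree at most $d$ with $p(0)=0$, and let $\|p\|$ be the sum of the moduli of its coefficients. The flows of the Toda hierarchy are
\[
 \dot J=[P,J],\qquad P:=p(J)^>-p(J)^<,
\]
and $p(z)=z$ gives (\ref{equ: toda}). By \cite[Chapter 12]{Teschl} there is a unique global bounded solution. It has $a_n(t)>0$, and $J(t)=Q(t)JQ(t)^T$, where the real orthogonal matrix $Q$ solves $\dot Q=PQ$, $Q(0)=1$. We write $J^{[p]}:=J(1)$. The solution of (\ref{equ: toda}) at time $t$ then corresponds to $p(z)=tz$.

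Constants may depend on $J$ and $d$, but not on $p$ or on the site $n$ chosen below. The matrix $P$ has bandwidth at most $d$ and entries of size $O(\|p\|)$. Gronwall's inequality in the norm $\sup_l e^{c|l-m|}|\psi(l)|$ therefore gives, for every $c>0$,
\begin{equation}\label{equ: Q}
 |Q(t)_{lm}|\leq\exp\big(C_c\|p\|-c|l-m|\big),\qquad 0\leq t\leq1 .
\end{equation}
So $Q(t)$ acts invertibly on sequences of at most exponential growth. By (\ref{equ: data}), all solutions of $J\psi=z\psi$ are of this kind, locally uniformly in $z$.

Let $K:=\|J\|$ and $\varrho(z):=\operatorname{dist}(z,[-K,K])$. We always write $z=\lambda+\ii\eta$, and the pairing $\langle\cdot,\cdot\rangle$ is bilinear. The Cauchy transform $f(z)=\int(s-z)^{-1}d\mu(s)$ of a probability measure on $[-K,K]$ satisfies
\begin{equation}\label{equ: cauchy}
 \frac{\varrho(z)}{(|z|+K)^2}\leq|f(z)|\leq\frac1{\varrho(z)} .
\end{equation}
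For the lower bound, take the real part of $(s_*-z)f(z)$, where $s_*\in[-K,K]$ is the point nearest to $z$.

For $z\notin[-K,K]$ let $\psi_\pm(\cdot,z)$ be the \emph{Weyl solutions}. They solve $J\psi=z\psi$, are square summable at $\pm\infty$, and satisfy $\psi_\pm(0,z)=1$. For any Jacobi matrix of norm $K$ with positive off-diagonal entries, the Weyl solutions have no zeros and
\begin{equation}\label{equ: ratio}
 \psi_+(l+1)/\psi_+(l)=-a_lf,\qquad \psi_-(l-1)/\psi_-(l)=-a_{l-1}f'
\end{equation}
with half-line $m$-functions $f,f'$, to which (\ref{equ: cauchy}) applies.

Let $\theta$ and $s$ be the solutions of $J\psi=z\psi$ with $\theta(0)=1$, $\theta(1)=0$ and $s(0)=0$, $s(1)=1/a_0$. Their entries are real polynomials in $z$. Set $g_0:=\langle\delta_0,(J-z)^{-1}\delta_0\rangle$. Then
\begin{gather}
 (J-z)^{-1}\delta_0=g_0\,(1_{l\geq0}\,\psi_++1_{l<0}\,\psi_-),\qquad g_0(\psi_+-\psi_-)=s,\label{equ: green}\\
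 \psi_+=\theta-a_0^2m_+s,\qquad M:=-1/g_0=z-b_0+a_0^2m_++a_{-1}^2m_- .\label{equ: M}
\end{gather}

Now fix $p$ and $n\in\Z$ with $N:=|n|+\|p\|\geq1$. Let $e:=Q(1)^T\delta_n$, which is a real unit vector, and define
\begin{gather*}
 \phi_\pm:=\langle e,\psi_\pm\rangle,\qquad S:=\langle e,s\rangle,\qquad \Theta:=\langle e,\theta\rangle,\\
 g:=\langle e,(J-z)^{-1}e\rangle,\qquad h:=\langle e,(J-z)^{-1}\delta_0\rangle .
\end{gather*}
Thus $g$ is the diagonal Green's function of $J^{[p]}$ at the site $n$. By (\ref{equ: Q}), $S$ and $\Theta$ are entire and real on $\R$, and
\begin{equation}\label{equ: phi+}
 \phi_+=\Theta-a_0^2m_+S,\qquad \phi_-=\phi_+-S/g_0 .
\end{equation}

\begin{lem}\label{lem: weyl}
The functions $\phi_\pm$ are holomorphic and have no zeros on $\C\setminus[-K,K]$, and
\begin{equation}\label{equ: product}
 g=g_0\,\phi_+\phi_- .
\end{equation}
Moreover $\log|\phi_-|=O(N)$ on compact subsets of $\C\setminus[-K,K]$, and
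\begin{equation}\label{equ: asymptotics}
 \log|\phi_-(z)|=\re p(z)+n\log|z|+O(N)\qquad\text{uniformly for }|z|\geq K+1.
\end{equation}
\end{lem}
\begin{proof}
The sequences $\psi_\pm^t:=Q(t)\psi_\pm$ are non-trivial solutions of $J(t)\psi=z\psi$. Split $\psi_\pm$ at $l=0$ and use (\ref{equ: Q}) for the growing half. This shows that $\psi_\pm^t$ is square summable at $\pm\infty$. So these are Weyl solutions of $J(t)$, and $\phi_\pm=\psi^1_\pm(n)\neq0$. Holomorphy follows from (\ref{equ: phi+}).

Write $A=p(J(t))$. Since $A\psi^t_\pm=p(z)\psi^t_\pm$, we have
\begin{equation}\label{equ: evolution}
 \partial_t\psi_+^t=(2A^>+A^=-p(z))\psi_+^t,\qquad \partial_t\psi_-^t=(p(z)-A^=-2A^<)\psi_-^t .
\end{equation}
The resolvent $G=(J(t)-z)^{-1}$ has entries $G_{lm}=G_{ml}=\psi^t_+(l)\psi^t_-(m)/W(t)$ for $l\geq m$. From $\dot G=[P,G]$ we get
\[
 \dot G_{nn}=2(PG)_{nn}=\frac{2}{W(t)}\Big[(A^>\psi^t_+)(n)\,\psi^t_-(n)-(A^<\psi^t_-)(n)\,\psi^t_+(n)\Big].
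\]
By (\ref{equ: evolution}) this equals $W(t)^{-1}\partial_t\big(\psi^t_+(n)\psi^t_-(n)\big)$. Hence $W$ is constant. As $1/W(0)=g_0$, we obtain (\ref{equ: product}).

By (\ref{equ: cauchy}) and (\ref{equ: ratio}), $|\psi^t_-(n-j)/\psi^t_-(n)|\leq(K/\varrho)^j$ for $j\geq1$. So (\ref{equ: evolution}) gives
\[
 \big|\partial_t\log\psi^t_-(n)-p(z)\big|\leq C\|p\|\,(1+\varrho^{-d}).
\]
At $t=0$, $\log|\psi_-(n)|$ is a sum of $|n|$ terms $\pm\log|a_lf'|$. By (\ref{equ: data}) and (\ref{equ: cauchy}) it is $O(|n|)$ on compact sets, and it equals $n\log|z|+O(|n|)$ for $|z|\geq K+1$.
\end{proof}

We now define the two normalizations $X_\pm:=g_0\phi_\pm$.

\begin{lem}\label{lem: decomposition}
There are entire functions $R_\pm$, real on $\R$, with $|R_\pm|\leq e^{CN}$ on each compact set, such that the following holds.
\begin{framed}
\noindent For $z\notin[-K,K]$:
\begin{enumerate}[(i)]
 \item $X_\pm=h+R_\pm$, where $|h|\leq1/\varrho$;
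 \item $X_+X_-=g_0\,g$ and $X_+-X_-=S$;
 \item $\im\begin{pmatrix}g&h\\h&g_0\end{pmatrix}\geq0$ if $\eta>0$.
\end{enumerate}
\end{framed}
\end{lem}
\begin{proof}
By (\ref{equ: green}), (i) holds with $R_+:=\langle e,1_{l<0}\,s\rangle$ and $R_-:=-\langle e,1_{l>0}\,s\rangle$. The bound on $R_\pm$ follows from (\ref{equ: Q}). Item (ii) restates (\ref{equ: product}) and (\ref{equ: phi+}). The matrix in (iii) represents the resolvent on the real vectors $e,\delta_0$.
\end{proof}

In other words, $X_+$ and $X_-$ have the same singularities. These are described by the spectral measure of the pair $e,\delta_0$, which has total variation at most one. The function $h$ is the decaying solution of the corresponding $\overline\partial$-problem.

We close this section with two facts on reflectionless matrices. Both are of a standard kind. We use that the boundary values of a non-zero Herglotz function are finite and non-zero almost everywhere.

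\begin{lem}\label{lem: two-sided}
A block $B$ which is reflectionless on a set of positive measure is infinite in both directions.
\end{lem}
\begin{proof}
Let $\wt g_m$ be its diagonal Green's functions. If $B$ is finite, they are real almost everywhere on $\R$, which is impossible. Suppose that $B$ lives on $\{m\geq0\}$, and let $f$ be the $m$-function of its restriction to $\{m\geq1\}$. Then
\[
 -1/\wt g_0=z-\wt b_0+\wt a_0^{\,2}f,\qquad \wt g_1=(\wt b_0-z)f\,\wt g_0 .
\]
At a point $\lambda\neq\wt b_0$ where $\wt g_0$ and $\wt g_1$ are both imaginary and non-zero, the second identity makes $f$ real. The first then makes $\wt g_0$ real, a contradiction.
\end{proof}

\begin{lem}\label{lem: soliton}
Let $\wt J$ be a Jacobi matrix on $\Z$ with all $\wt a_m>0$. Suppose that it is reflectionless on $[-2,2]$ and that $\sigma(\wt J)\subset[-2,2]\cup\{\lambda\}$, where $|\lambda|=2\cosh\kappa>2$. Then $\wt J=J^0$ or $\wt J=\sol_{\lambda,x}$ for some $x$. In the second case the normalized eigenvector satisfies
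\begin{equation}\label{equ: mass}
 \sum_{m\leq n}\varphi(m)^2=\tfrac12\big(1+\tanh(\kappa(n-x))\big).
\end{equation}
\end{lem}
\begin{proof}
After replacing $\wt b$ by $-\wt b$ if necessary, $\lambda>2$. A Herglotz function is determined up to a positive factor by its boundary argument. The function $\wt g_m$ is imaginary on $(-2,2)$, and it is real and increasing on $(2,\lambda)$. Therefore
\begin{equation}\label{equ: g soliton}
 \wt g_m(z)=-\frac{z-\mu_m}{(z-\lambda)\sqrt{z^2-4}},\qquad\mu_m\in[2,\lambda].
\end{equation}
The residue at $\lambda$ and the expansion at infinity give
\[
 \wt b_m=\lambda-\mu_m=2\sinh\kappa\;\varphi(m)^2,\qquad \wt a_m^{\,2}+\wt a_{m-1}^{\,2}+\wt b_m^{\,2}=2+\lambda\wt b_m ,
\]
where $\varphi:=0$ if $\lambda$ is not an eigenvalue. Eigenvectors of isolated eigenvalues decay exponentially. So at each end $\wt J$ converges exponentially fast to a matrix of period two with zero diagonal. By (\ref{equ: g soliton}) this matrix has Green's function $-(z^2-4)^{-1/2}$, so it is $J^0$.

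Thus scattering theory applies \cite[Chapter 10]{Teschl}. As $m\to+\infty$,
\[
 \wt g_m(2\cos\omega+\ii0)=\frac{\ii}{2\sin\omega}\big(1+r(\omega)e^{-2\ii m\omega}\big)+o(1),\qquad 0<\omega<\pi,
\]
where $r$ is the reflection coefficient. The real part vanishes for all $m$, so $r=0$. With $r=0$ and at most one eigenvalue, the Marchenko equation gives $J^0$ or (\ref{equ: soliton}). Summing the formula for $\wt b_m$ yields (\ref{equ: mass}).
\end{proof}

\section{Separating the Spectrum}\label{sec: separating}
In Sections \ref{sec: separating}--\ref{sec: last} we fix sequences $p_k$, $n_k$ with
\[
 N_k:=|n_k|+\|p_k\|\to\infty,\qquad \tau^{n_k}J^{[p_k]}\to\wt J\ \text{ entrywise}.
\]
The objects $N,\phi_\pm,X_\pm,R_\pm,S,g,h$ now depend on $k$, and we suppress this index. Entrywise convergence of uniformly bounded Jacobi matrices is strong convergence. Hence
\[
 g\to\wt g:=\langle\delta_0,(\wt J-z)^{-1}\delta_0\rangle\qquad\text{locally uniformly off }[-K,K].
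\]
By Lemma \ref{lem: weyl} we may pass to a subsequence along which $p_k/N_k\to p$ and $n_k/N_k\to v$, with $\|p\|+|v|=1$, and
\begin{equation}\label{equ: def U}
 N^{-1}\log|\phi_-|\to U\qquad\text{locally uniformly on }\C\setminus[-K,K].
\end{equation}
The function $U$ plays the role of the real part of the phase in \cite{Saalmann}. It is harmonic, satisfies $U(\overline z)=U(z)$, and
\begin{equation}\label{equ: U infinity}
 U(z)=\re p(z)+v\log|z|+O(1),\qquad|z|\to\infty .
\end{equation}
In particular $U$ is not constant. From (\ref{equ: cauchy}) and (\ref{equ: product}) we get
\begin{equation}\label{equ: X limit}
 N^{-1}\log|X_\pm|\to\mp U,\qquad N^{-1}\log^+|R_\pm|\to\max(\mp U,0)
\end{equation}
locally uniformly off $[-K,K]$. The second limit follows from the first because $h$ is locally bounded there.

The functions $N^{-1}\log^+|R_\pm|$ are subharmonic, and locally uniformly bounded in all of $\C$. So $U$ is locally bounded in $\C$, and dominated convergence gives
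\begin{equation}\label{equ: subharmonic}
 \Delta|U|\geq0\qquad\text{in }\mathcal D'(\C).
\end{equation}
This is similar to the subharmonicity of the Lyapunov exponent \cite{CS}.

Let $D_r(\lambda_0)$ be the open disc with center $\lambda_0$ and radius $r$, and let $D_r^+(\lambda_0)$ be its upper half. Define the open sets
\[
 I_\pm:=\{\lambda_0\in\R : \pm U>0\text{ on }D_r^+(\lambda_0)\text{ for some }r>0\}.
\]

\begin{prop}\label{prop: sign}
The set $Z:=\R\setminus(I_+\cup I_-)$ has at most $d$ points. If $p(z)=cz$ with $c\geq0$, then $I_-=(-\infty,\xi)$ and $I_+=(\xi,\infty)$ for some $\xi\in[-\infty,\infty]$.
\end{prop}
\begin{proof}
By a \emph{nodal domain} we mean a component of $\{z\in\C^+:U(z)\neq0\}$.

\emph{Step 1: every nodal domain is unbounded.} The function $V=|U|$ is non-negative, locally bounded and subharmonic. By Caccioppoli's inequality $V\in H^1_{\rm loc}(\C)$, and $\int\nabla V\cdot\nabla\zeta\leq0$ for all compactly supported $\zeta\in H^1(\C)$ with $\zeta\geq0$.

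Let $\Omega$ be a bounded nodal domain. The function $V1_\Omega$ is locally Lipschitz in $\C^+$ with gradient $1_\Omega\nabla V$, so it lies in $H^1(\C^+)$. Its even reflection is an admissible $\zeta$. We obtain $\int_\Omega|\nabla U|^2=0$, which is impossible since $U$ is not constant.

\emph{Step 2: there are at most $d+1$ nodal domains.} The error term in (\ref{equ: U infinity}) is harmonic and bounded near infinity. If $p$ has degree $d'\geq1$, it follows that $r^{-d'}U(re^{\ii\omega})$ converges in $C^1[0,\pi]$ to a non-zero multiple of $\cos d'\omega$. So $U$ has exactly $d'$ zeros on each large semicircle. If $p=0$, it has none. By Step 1, any finite family of nodal domains meets every sufficiently large semicircle. The claim follows, and for $p=0$ there is only one nodal domain.

\emph{Step 3: accessible points are dense.} For a nodal domain $\Omega$, let $A(\Omega)$ be the set of $\lambda\in\R$ with $\lambda+\ii\eta\in\Omega$ for all small $\eta>0$. Let $I$ be a bounded open interval. By Fatou's theorem $U$ has vertical limits almost everywhere on $I$. A point with a non-zero limit belongs to some $A(\Omega)$.

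If almost all limits vanish, then $U|_{\C^+}$ extends harmonically across $I$ by odd reflection. Its normal derivative cannot vanish identically on $I$, since $U\not\equiv0$. A point where it does not vanish belongs to some $A(\Omega)$. So the union of the sets $A(\Omega)$ is dense in $\R$.

\emph{Step 4: each $A(\Omega)$ is an interval.} Let $\lambda_1<\lambda_2$ lie in $A(\Omega)$. Join them by a simple arc which lies in $\Omega$ except for its endpoints. Together with $[\lambda_1,\lambda_2]$ it bounds a Jordan domain $G\subset\C^+$. Any other nodal domain is unbounded and misses $\partial G$, so it misses $G$.

Hence $U$ does not change sign in $G$. By the strong maximum principle it has no zeros there, so $G\subset\Omega$. Since $G$ contains a half-disc around each point of $(\lambda_1,\lambda_2)$, this interval lies in $A(\Omega)$ and in $I_+\cup I_-$.

We have found at most $d+1$ disjoint intervals with dense union. Their interiors lie in $I_+\cup I_-$ and omit at most $d$ points.

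Now let $p(z)=cz$. If $c>0$, there are at most two nodal domains, and $U(\lambda)\to\pm\infty$ as $\lambda\to\pm\infty$. This gives the last claim with $\xi\in\R$. If $c=0$, there is one nodal domain and $U$ has the sign of $v$ on it. Then $\xi=\mp\infty$ for $v=\pm1$.
\end{proof}

\section{The $\overline\partial$-Remainder}\label{sec: dbar}
Above $I_+$ the function $X_+$ is exponentially small, by (\ref{equ: X limit}). This says nothing yet about the real axis, where the absolutely continuous spectrum is seen. The following estimate closes that gap. Its final step is a variant of Domar's doubling argument \cite{Domar}.

\begin{prop}\label{prop: bounded}
Let $\lambda_0\in I_+$. There is a disc around $\lambda_0$ on which $R_+$ is bounded uniformly in $k$.
\end{prop}
\begin{proof}
An affine change of the variable $z$ only affects constants. So we assume that $\lambda_0=0$ and $U>0$ on $D_2^+$, and we take $k$ large. Set
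\[
 H(r):=\max_{|z|\leq r}\log^+|R_+(z)| .
\]
By (\ref{equ: X limit}) and dominated convergence, $N^{-1}\log^+|R_+|\to0$ in $L^1(D_2)$. The mean value inequality gives
\begin{equation}\label{equ: H small}
 H(1)=o(N).
\end{equation}

We need a harmonic majorant for $h$. Write $4h=f_+-f_-$, where
\[
 f_\pm:=\langle e\pm\delta_0,(J-z)^{-1}(e\pm\delta_0)\rangle .
\]
In $\C^+$ we have $\im f_\pm\geq0$ and $|f_\pm|\leq C/\eta$. For $\im w\geq0$ one has $\log(1+|w|)\leq|w|^{1/2}\leq\sqrt2\,\re\sqrt{-\ii w}$. Hence the harmonic function $F:=\sqrt2\,\re\big(\sqrt{-\ii f_+}+\sqrt{-\ii f_-}\big)$ satisfies
\[
 \log(1+|h|)\leq F\leq C\eta^{-1/2}\qquad\text{in }\C^+.
\]

Let $\frac12\leq r\leq1$. Since $X_+=h+R_+$ has no zeros in $\C^+$, the function
\[
 w:=H(r)+F-\log|X_+|
\]
is harmonic and non-negative in $D_r^+$. By (\ref{equ: X limit}), $w(\ii/4)\geq\frac12U(\ii/4)N$. The map $z\mapsto-(z/r+r/z)$ takes $D_r^+$ onto $\C^+$, and Harnack's inequality in $\C^+$ yields
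\[
 w(z)\geq c\,\eta\,(r-|z|)\,w(\ii/4)\geq c_1N\eta\,(r-|z|),\qquad z\in D_r^+ .
\]
Use $|R_+|\leq|X_+|+|h|$ and the symmetry $R_+(\overline z)=\overline{R_+(z)}$. For $|z|\leq r-\delta$ we find
\[
 \log^+|R_+(z)|\leq\max\big(H(r)-c_1N\delta|\eta|,\,0\big)+C|\eta|^{-1/2}.
\]
Now average over discs of radius $\delta$. Since $\log^+|R_+|$ is subharmonic,
\begin{equation}\label{equ: recursion}
 H(r-2\delta)\leq C_0\Big(\frac{H(r)^2}{N\delta^2}+\delta^{-1/2}\Big),\qquad\tfrac12\leq r-2\delta<r\leq1,
\end{equation}
with $C_0$ independent of $k$, $r$ and $\delta$.

Choose $A$ with $C_0(4A^{-2}+A^{-1/2})<1$. We may assume that $H_0:=H(1/2)>0$. Put
\[
 H_j:=2^jH_0,\qquad\delta_j:=A\big((H_j/N)^{1/2}+H_j^{-2}\big),\qquad r_0:=\tfrac12,\qquad r_{j+1}:=r_j+2\delta_j .
\]
If $H(r_j)\geq H_j$ and $r_{j+1}\leq1$, then $H(r_{j+1})\geq H_{j+1}$. Otherwise (\ref{equ: recursion}) would give
\[
 H_j\leq C_0(4A^{-2}+A^{-1/2})H_j<H_j .
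\]
Let $j_*$ be the first index with $H_{j_*}>H(1)$. Summing two geometric series,
\[
 \sum_{j<j_*}\delta_j\leq4A\big(H(1)/N\big)^{1/2}+2AH_0^{-2}.
\]
If this sum were at most $\frac14$, we would have $r_{j_*}\leq1$ and $H(1)\geq H(r_{j_*})\geq H_{j_*}$, which is false. By (\ref{equ: H small}) we conclude that $2AH_0^{-2}>\frac18$ for large $k$. Thus $H(1/2)\leq4\sqrt A$.
\end{proof}

\section{The Last Modification}\label{sec: last}
Fix $\lambda_0\in I_+$. By Proposition \ref{prop: bounded} there is $\rho>0$ such that $U>0$ on $D^+_{3\rho}(\lambda_0)$ and $R_+$ is uniformly bounded on $D_{3\rho}(\lambda_0)$. Since $R_+$ is real on $\R$, Cauchy's estimate gives
\begin{equation}\label{equ: im R}
 |\im R_+|\leq C|\eta|\qquad\text{on }D_{2\rho}(\lambda_0).
\end{equation}

For $\gamma\in\C^+$ put $\beta:=-1/\gamma\in\C^+$ and
\[
 \Gamma:=g-\frac{X_+^2}{g_0+\beta}.
\]
With $h$ in place of $X_+$, this would be the Green's function at the vector $e$ after a dissipative change of $b_0$. The underlying idea, that a change near the origin should not affect the limit, is the one behind \cite{BP,Remling1}. By (\ref{equ: X limit}),
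\begin{equation}\label{equ: Gamma limit}
 \Gamma\to\wt g\qquad\text{locally uniformly in }D^+_{3\rho}(\lambda_0).
\end{equation}

\begin{lem}\label{lem: herglotz}
For each $\gamma\in\C^+$ and all large $k$, we have $\im\Gamma>0$ on the rectangle
\[
 \Pi:=\{|\lambda-\lambda_0|<\rho/2,\ 0<\eta<\rho\}.
\]
\end{lem}
\begin{proof}
Let
\[
 Y:=\begin{pmatrix}g&X_+\\X_+&g_0+\beta\end{pmatrix},\qquad w:=\begin{pmatrix}1\\-X_+/(g_0+\beta)\end{pmatrix}.
\]
Then $Yw=(\Gamma,0)^T$, so $\Gamma=w^*Yw$. By Lemma \ref{lem: decomposition} (i), (iii) and (\ref{equ: im R}),
\begin{equation}\label{equ: almost}
 \im\Gamma\geq\im\beta\,|w_2|^2-2|\im R_+|\,|w_2|\geq-\frac{|\im R_+|^2}{\im\beta}\geq-C_\gamma\eta^2
\end{equation}
on $D^+_{2\rho}(\lambda_0)$.

On the wider rectangle $|\lambda-\lambda_0|\leq\rho$, $0<\eta\leq\rho$ we compare with the harmonic function
\[
 q:=\eta\,\big(\rho^2+\eta^2-3(\lambda-\lambda_0)^2\big).
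\]
Choose $\epsilon>0$ with $\epsilon q<\im\wt g$ on the top side. By (\ref{equ: Gamma limit}), $\im\Gamma\geq\epsilon q$ there for large $k$.

On the vertical sides $q\leq-\rho^2\eta$. There $\im\Gamma\geq\epsilon q$ follows from (\ref{equ: almost}) if $\eta\leq\epsilon\rho^2/C_\gamma$. For larger $\eta$ it follows from (\ref{equ: Gamma limit}), once $k$ is large. At the bottom side, (\ref{equ: almost}) gives $\liminf(\im\Gamma-\epsilon q)\geq0$.

The minimum principle yields $\im\Gamma\geq\epsilon q$ in the whole rectangle, and $q>0$ on $\Pi$.
\end{proof}

\begin{prop}\label{prop: reflectionless}
We have $\re\wt g(\lambda+\ii0)=0$ for almost every $\lambda\in\Sigma_+\cap I_+$.
\end{prop}
\begin{proof}
It suffices to treat $A:=\Sigma_+\cap(\lambda_0-\rho/2,\lambda_0+\rho/2)$. By Lemma \ref{lem: herglotz}, the functions $\arg\Gamma$ are harmonic on $\Pi$ with values in $(0,\pi)$, and they converge to $\arg\wt g$. A bounded harmonic function is the Poisson integral of its boundary values and determines them. Therefore, for each $\gamma$,
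\begin{equation}\label{equ: weak}
 \arg\Gamma(\cdot+\ii0)\to\arg\wt g(\cdot+\ii0)\qquad\text{weak-$*$ in }L^\infty(A).
\end{equation}

We compute the left side. By (\ref{equ: product}) and (\ref{equ: phi+}), $g=g_0\phi_+^2-\phi_+S$. Also $g_0^2/(g_0+\beta)=g_0+1/(M+\gamma)$. Hence
\[
 \Gamma=-\phi_+S-\frac{\phi_+^2}{M+\gamma}.
\]
For almost every $\lambda\in A$ the boundary values of $m_\pm$ and $\phi_+$ are finite, and $\phi_+\neq0$. Put $y:=a_0^2\im m_+(\lambda+\ii0)>0$. Then (\ref{equ: phi+}) gives $S=-\im\phi_+/y$, and so
\begin{equation}\label{equ: boundary}
 \Gamma=\frac{\ii|\phi_+|^2}{2y}\,(1-\zeta u_k),\qquad u_k:=\frac{\phi_+}{\overline{\phi_+}},\qquad\zeta:=1-\frac{2\ii y}{M+\gamma}.
\end{equation}
Here $|u_k|=1$, and $u_k$ does not depend on $\gamma$. The number $\zeta=\zeta(\lambda,\gamma)$ does not depend on $k$. By (\ref{equ: M}), $\im(M+\gamma)>y$, so $|\zeta|<1$. Consequently
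\[
 \arg\Gamma=\frac\pi2-\im\sum_{j\geq1}\frac{\zeta^ju_k^j}{j}.
\]

Pass to a subsequence along which $u_k^j$ converges weak-$*$ in $L^\infty(A)$ to some $w_j$, for every $j\geq1$. Then $|w_j|\leq1$. The series converges uniformly on each set $\{|\zeta|\leq1-\epsilon\}$, so (\ref{equ: weak}) gives
\begin{equation}\label{equ: constant}
 \frac\pi2-\arg\wt g(\lambda+\ii0)=\im\sum_{j\geq1}\frac{\zeta(\lambda,\gamma)^j\,w_j(\lambda)}{j}.
\end{equation}
For almost every $\lambda\in A$ this holds simultaneously for all $\gamma$ in a countable dense subset of $\C^+$.

Fix such a $\lambda$. The right side of (\ref{equ: constant}) is a harmonic function of $\zeta$ in the unit disc, and it vanishes at $\zeta=0$. Since $\gamma\mapsto\zeta$ is a M\"obius map and the left side does not depend on $\gamma$, this function is constant on an open set. So it vanishes identically, and $\arg\wt g(\lambda+\ii0)=\pi/2$.
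\end{proof}

\begin{prop}\label{prop: spectrum}
If $\lambda_0\in I_+\setminus\sess(J_+)$, then $\wt g$ extends holomorphically to a neighbourhood of $\lambda_0$.
\end{prop}
\begin{proof}
Shrink $\rho$ so that $(z-\lambda_0)m_+$ is holomorphic on $D_{2\rho}(\lambda_0)$. By (\ref{equ: phi+}), so are
\[
 f_1:=(z-\lambda_0)\phi_+,\qquad f_2:=(z-\lambda_0)\phi_+S .
\]
Off the real axis, $\phi_+=X_+/g_0$ and $\phi_+S=X_+^2/g_0-g$. Proposition \ref{prop: bounded} gives $|X_+|\leq C/|\eta|$, so (\ref{equ: cauchy}) yields $|f_1|+|f_2|\leq C|\eta|^{-3}$.

On the circle $|z-\lambda_0|=\rho$ we have $|(z-\lambda_0)^2-\rho^2|=2\rho|\eta|$. Multiply $f_1$ and $f_2$ by the cube of $(z-\lambda_0)^2-\rho^2$ and apply the maximum principle. It follows that both are uniformly bounded on $D_{\rho/2}(\lambda_0)$.

Off the axis $X_+\to0$, so $f_1\to0$ and $f_2\to-(z-\lambda_0)\wt g$. By Vitali's theorem both converge on the whole disc $D_{\rho/2}(\lambda_0)$.

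Let $c$ be the residue of $-a_0^2m_+$ at $\lambda_0$, which does not depend on $k$. Then $f_1(\lambda_0)=cS(\lambda_0)$ and $f_2(\lambda_0)=cS(\lambda_0)^2$. Since the first value tends to zero, so does the second. Thus $(z-\lambda_0)\wt g$ extends holomorphically and vanishes at $\lambda_0$.
\end{proof}

The reflection $l\mapsto-l$ of the lattice replaces $(p_k,n_k)$ by $(-p_k,-n_k)$. It exchanges $J_+$ with $J_-$ and $\phi_+$ with $\phi_-$, so it replaces $U$ by $-U$. Hence Propositions \ref{prop: reflectionless} and \ref{prop: spectrum} also hold with $I_-,\Sigma_-,J_-$ in place of $I_+,\Sigma_+,J_+$.

\section{Proof of Theorem \ref{thm: main}}\label{sec: proof1}
We first prove the statement for the whole hierarchy.

\begin{thm}\label{thm: hierarchy}
Assume (\ref{equ: data}). Let $p_k$ be real polynomials of degree at most $d$ with $p_k(0)=0$. Suppose that $|n_k|+\|p_k\|\to\infty$ and that $\tau^{n_k}J^{[p_k]}\to\wt J$ entrywise. For every block $B$ of $\wt J$ there is a partition $\R=I_-\cup Z\cup I_+$, with $I_\pm$ open and $\#Z\leq d$, such that $B$ is reflectionless on $(\Sigma_-\cap I_-)\cup(\Sigma_+\cap I_+)$ and
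\[
 \sigma(B)\subset\big(\sess(J_-)\cap I_-\big)\cup Z\cup\big(\sess(J_+)\cap I_+\big).
\]
\end{thm}
\begin{proof}
After adding a constant to $n_k$, we may assume that $B$ contains the site $0$. Choose a subsequence as in Section \ref{sec: separating}, and take $U$, $I_\pm$ and $Z$ from there.

Let $m$ be another site of $B$. Replacing $n_k$ by $n_k+m$ multiplies $\phi_-$ by $|m|$ ratios of the form (\ref{equ: ratio}) for $J^{[p_k]}$, or by their inverses. The off-diagonal entries which occur in them converge to entries of $B$, which are positive. By (\ref{equ: cauchy}), $\log|\phi_-|$ changes only by $O(1)$, locally uniformly off $[-K,K]$. So $U$ and $I_\pm$ are the same for all sites of $B$.

Proposition \ref{prop: reflectionless} and its mirror image now show that $B$ is reflectionless on the stated set.

Let $\lambda_0\in I_\pm\setminus\sess(J_\pm)$. By Proposition \ref{prop: spectrum}, the spectral measure of each site of $B$ vanishes near $\lambda_0$. Two adjacent sites form a cyclic set for $B$, unless $B$ has only one site, which is then cyclic. Hence $\lambda_0\notin\sigma(B)$.
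\end{proof}

For Theorem \ref{thm: main} take $p_k(z)=t_kz$. Then $p(z)=cz$ with $c\geq0$, and Proposition \ref{prop: sign} gives $I_-=(-\infty,\xi)$ and $I_+=(\xi,\infty)$. This proves (i) and (ii).

By (i), every block is reflectionless on $\Sigma_+\cap\Sigma_-$. If this set has positive measure, Lemma \ref{lem: two-sided} shows that every block is infinite in both directions, so there is only one. \qed

\begin{rem}
Suppose that $E_\pm:=\sess(J_\pm)$ are finite unions of intervals and that $E_\pm\setminus\Sigma_\pm$ are null sets. This is the case if $J$ is $\ell^2$-close to two possibly different finite-gap matrices at $\pm\infty$. Theorem \ref{thm: main} then says that every block of every limit is reflectionless on
\[
 \big(E_-\cap(-\infty,\xi]\big)\cup\big(E_+\cap[\xi,\infty)\big),
\]
and has no other spectrum except possibly $\xi$. This is the band structure known from the shock and rarefaction problems \cite{VDO,DKKZ,EMT}. We do not compute $\xi$ as a function of $n/t$ here.
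\end{rem}

\section{Proof of Theorems \ref{thm: resolution} and \ref{thm: finite gap}}\label{sec: proof2}
Assume the hypotheses of Theorem \ref{thm: finite gap}. Let $\wt J$ be an entrywise limit of $\tau^{n_k}J(t_k)$ with $t_k\to\infty$. By Theorem \ref{thm: main}, all $\wt a_m$ are positive, $\wt J$ is reflectionless on $E$, and $E\subset\sigma(\wt J)\subset E\cup\{\xi\}$.

Strong convergence gives $\sigma(\wt J)\subset\sigma(J)$. So a point of $\sigma(\wt J)\setminus E$ is an eigenvalue of $J$, and $\wt J\in\mathcal T$. Since every sequence $\tau^{n_k}J(t_k)$ has a convergent subsequence, Theorem \ref{thm: finite gap} follows. \qed

\medskip
We turn to Theorem \ref{thm: resolution}. For data of finite energy, its hypotheses follow from Weyl's theorem and \cite[Theorem 1]{KS}, applied to $J_\pm$. By the preceding argument and Lemma \ref{lem: soliton}, every limit $\wt J$ is either $J^0$ or a single soliton $\sol_{\lambda,x}$ with $\lambda\in\mathcal Z$. It remains to locate the solitons.

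\emph{The centers.} Fix $\lambda=\pm2\cosh\kappa\in\mathcal Z$. It is a simple isolated eigenvalue of $J(t)$. Let $\varphi_t$ be a real normalized eigenvector. The Combes--Thomas estimate on a small circle around $\lambda$ gives
\[
 |\varphi_t(l)\varphi_t(m)|\leq Ce^{-c|l-m|},
\]
uniformly in $t$. Taking for $l$ a maximum point $l_t$ of $|\varphi_t|$, we get $\varphi_t(m)^2\leq Ce^{-c|m-l_t|}$.

Let $F_t(n):=\sum_{m\leq n}\varphi_t(m)^2$, and let $\nu_\lambda(t)$ be the first $n$ with $F_t(n)\geq\frac12$. Then $\nu_\lambda(t)-l_t$ is bounded, so $\varphi_t$ is uniformly localized around $\nu_\lambda(t)$. Guided by (\ref{equ: mass}), we define
\[
 x_\lambda(t):=\nu_\lambda(t)-\kappa^{-1}\operatorname{artanh}\big(2F_t(\nu_\lambda(t))-1\big).
\]

Let $t_k\to\infty$ and $\tau^{n_k}J(t_k)\to\wt J$. The spectral projections for $\lambda$ are contour integrals of the resolvent, so they converge strongly. Along a subsequence one of two cases occurs.
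\begin{enumerate}[(a)]
 \item $\nu_\lambda(t_k)-n_k$ is constant. Then the shifted eigenvectors converge in $\ell^2$, up to sign. So $\lambda$ is an eigenvalue of $\wt J$, and $\wt J=\sol_{\lambda,x}$ for some $x$. By (\ref{equ: mass}), $x_\lambda(t_k)-n_k\to x$.
 \item $|\nu_\lambda(t_k)-n_k|\to\infty$. Then the projections tend to zero, and $\lambda\notin\sigma(\wt J)$.
\end{enumerate}
Case (a) with $n_k=\nu_\lambda(t_k)$ shows that $x_\lambda(t)-\nu_\lambda(t)$ is bounded for large $t$.

\emph{The velocities.} Let $n_k=\nu_\lambda(t_k)$ and $\tau^{n_k}J(t_k)\to\sol_{\lambda,x}$, and let $s_k\to s$ in $[0,1]$. By the Arzel\`a--Ascoli theorem and uniqueness of bounded solutions of (\ref{equ: toda}),
\[
 \tau^{n_k}J(t_k+s_k)\to\sol_{\lambda,x+v_\lambda s}.
\]
This excludes case (b) at the times $t_k+s_k$, so (a) gives $x_\lambda(t_k+s_k)-x_\lambda(t_k)\to v_\lambda s$. The sequences were arbitrary. Therefore
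\[
 \sup_{0\leq s\leq1}|x_\lambda(t+s)-x_\lambda(t)-v_\lambda s|\to0,
\]
and $x_\lambda(t)/t\to v_\lambda$.

\emph{The remainder.} Choose $t_k\to\infty$ and $n_k$ such that the entries at the sites $n_k$ realize the upper limit in (\ref{equ: resolution}). Pass to a subsequence along which $\tau^{n_k}J(t_k)\to\wt J$ and each $\lambda\in\Lambda$ is in case (a) or (b). The solitons in case (b) contribute nothing in the limit. At most one $\lambda$ is in case (a), because $\wt J$ has at most one eigenvalue.

If there is such a $\lambda$, its soliton converges to $\wt J$, and the remainder at $n_k$ tends to zero. If there is none, then $\wt J=J^0$ or $\wt J=\sol_{\lambda,x}$ with $\lambda\in\mathcal Z\setminus\Lambda$. Finally, (\ref{equ: soliton}) gives
\[
 \|\sol_{\lambda,x}-J^0\|_\infty\leq2\cosh\kappa-2=|\lambda|-2 .
\]
This proves (\ref{equ: resolution}). \qed

\begin{rem}
Equation (\ref{equ: toda}) is invariant under $(a,b,t)\mapsto(a,-b,-t)$. So all results also hold as $t\to-\infty$. In Theorem \ref{thm: main} the two sides of $\xi$ are then exchanged.
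\end{rem}

\end{document}
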